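\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\TL}{\mathsf{E}}
\newcommand{\ot}{\otimes}

\begin{document}
\title{\bf Percolation tomography on planar graphs and lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the inverse boundary problem for bond percolation, and for the
random-cluster model with any cluster weight $q>0$, on reduced planar graphs.
The data are the probabilities of the ways in which the boundary vertices can
be connected. We prove that two reduced networks have the same data if and only
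if they are related by star--triangle moves satisfying the Yang--Baxter
condition. Thus the data always determine the weights on a known graph, and for
generic weights they determine the graph too. We also give explicit
reconstruction formulas, which recover all the weights on any finite subset of
$\mathbb Z^d$, $d\ge2$.
\end{abstract}

\section{Introduction}

The task of recovering the interior of a network from its behavior at the
boundary occurs for electrical circuits~\cite{CM,CIM,CGV}, communication
networks~\cite{CDHT} and spin systems~\cite{GP}. One asks whether the data
determine the parameters on a known graph and, more ambitiously, which different
networks produce the same data. Here we study both questions for percolation.
Each edge is open with an unknown probability, and an observer sees only which
boundary vertices are joined by open paths.

A {\it network} is a finite graph $G=(V,E)$ with a set $\partial V\subset V$ of
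boundary vertices and a weight $y_e>0$ on each edge. Fix a known number $q>0$.
The random-cluster measure~\cite{Grimmett} gives a set $\omega\subset E$ of open
edges the probability
\begin{equation}
\mathbb P(\omega)\ \propto\ q^{k(\omega)}\prod_{e\in\omega}y_e,
\end{equation}
where $k(\omega)$ is the number of components, or {\it clusters}, of
$(V,\omega)$. For $q=1$ this is Bernoulli percolation with edge probabilities
$p_e=y_e/(1+y_e)$. The clusters induce a partition $\pi(\omega)$ of
$\partial V$, and we define the {\it boundary law} by
\begin{equation}
\Lambda(\pi)=\mathbb P\big(\pi(\omega)=\pi\big).
\end{equation}
Our goal is to determine the network from $\Lambda$.

There is a classical obstruction. Suppose that the weights of a triangle satisfy
\begin{equation}\label{eq:st}
y_1y_2y_3+y_1y_2+y_2y_3+y_3y_1=q .
\end{equation}
Replace the triangle by a star with a new interior center, giving weight $q/y_i$
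to the edge opposite the $i$th side. Then $\Lambda$ is
unchanged~\cite[Section 6.6]{Grimmett}. In a planar network, a {\it
star--triangle move} will mean this replacement, applied to a face satisfying
\eqref{eq:st}, or its inverse. These moves underlie Baxter's
$Z$-invariance~\cite{Baxter} and the universality theory of isoradial
graphs~\cite{DLM}.

For graphs drawn in a disc, the corresponding problem has been solved for two
models. Curtis, Ingerman and Morrow~\cite{CIM} and Colin de Verdi\`ere, Gitler
and Vertigan~\cite{CGV} proved that a reduced electrical network is determined
by its response matrix up to $Y$--$\Delta$ transformations. This is the spanning
forest limit $q\to0$ of our problem~\cite{KW}. Galashin and
Pylyavskyy~\cite{GP} proved the analogous theorem for boundary spin correlations
of the Ising model, which are functions of $\Lambda$ at $q=2$. Both theories
rest on determinantal formulas, which are not available for percolation. In
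both, every triangle can be turned into a star, whereas here this is possible
only on the hypersurface \eqref{eq:st}. For percolation itself, the uniqueness
results known to us concern trees~\cite{CDHT}. The numerical study~\cite{Deyo}
treats the different problem of recovering one fixed configuration of diodes. In
higher dimensions, Deng and Jin~\cite{DJ} have proved uniqueness for electrical
networks on lattice cubes.

We answer both questions for reduced planar networks and every $q>0$, with no
smallness or genericity assumption. We show that star--triangle moves account
for all coincidences between boundary laws, which is a converse to Baxter's
invariance. The main step is to cut two networks with the same data along one
strand of their medial graphs. We prove that the resulting pieces can differ
only by a product of $R$-matrices, and this forces \eqref{eq:st} on every
triangle that has to be moved. As in~\cite{CIM}, the network is then dismantled
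from the boundary inwards.

Section~\ref{sec:planar} expresses the boundary law as an operator and proves
the classification, Theorem~\ref{thm:main}. Section~\ref{sec:rec} contains
reconstruction formulas and examples. In Section~\ref{sec:lattice} we drop
planarity and treat finite subsets of $\mathbb Z^d$.

\section{Circular planar networks}\label{sec:planar}

\subsection{Forward problem}

We first recall the loop and six-vertex descriptions of the model,
following~\cite{BKW,Baxter}.

A network is {\it circular planar} if it is embedded in a closed disc and meets
the circle exactly in its $n$ boundary vertices. We identify networks that
differ by an isotopy fixing the circle. To form the {\it medial diagram}, put a
{\it terminal} on the circle on each side of each boundary vertex, put a
crossing on each edge, and join these points around the faces in the usual way.
The curves that go straight through the crossings are the {\it strands}. A
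diagram is {\it reduced} if no strand is closed, no strand crosses itself, and
no two strands cross twice. A network is reduced (or {\it critical}~\cite{CIM})
if its medial diagram is. In a reduced diagram, two strands cross exactly when
their terminals interlace.

Put $\delta=\sqrt q$, and define a function $s$ and a number $\lambda>0$ by
\[
\begin{array}{lll}
s(u)=\sin u, & \delta=2\cos\lambda,\ \ \lambda<\pi/2, & \text{if } q<4,\\
s(u)=u, & \lambda=1, & \text{if } q=4,\\
s(u)=\sinh u, & \delta=2\cosh\lambda, & \text{if } q>4.
\end{array}
\]
In each case $s$ is odd, $s>0$ on $(0,2\lambda]$, and
\begin{equation}\label{eq:trig}
\begin{split}
s(\lambda-u)+\delta s(u)&=s(\lambda+u),\\
s(u)s(\lambda-v)+s(v)s(\lambda+u)&=s(\lambda)s(u+v),\\
s(\lambda-u)s(\lambda-v)-s(u)s(v)&=s(\lambda)s(\lambda-u-v).
\end{split}
\end{equation}
The function $x(u)=s(u)/s(\lambda-u)$ is strictly increasing on
$(-\lambda,\lambda)$ and maps $(0,\lambda)$ onto $(0,\infty)$. Write
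$y_e=\delta x(u_e)$ with $u_e\in(0,\lambda)$. At the crossing on $e$, label the
two corners facing the endpoints of $e$ by $\lambda-u_e$, and the other two by
$u_e$. From now on all diagrams carry such labels: opposite labels are equal,
adjacent labels sum to $\lambda$, and labels lie in $(0,\lambda)$ unless we say
otherwise.

An interior region with three corners is a {\it flat triangle} if its labels sum
to $\lambda$. A {\it flip} slides one side of a flat triangle across the
opposite crossing, with each pair of strands keeping the labels at its crossing.
By \eqref{eq:trig},
\begin{equation}\label{eq:add}
x(u+v)=\frac{x(u)+x(v)+\delta x(u)x(v)}{1-x(u)x(v)},
\end{equation}
and for $u,v\in(0,\lambda)$ the denominator is positive exactly when
$u+v<\lambda$. Since $x(\lambda-u)=1/x(u)$, condition \eqref{eq:st} is
equivalent to $u_1+u_2+u_3=\lambda$. Flips of a medial diagram are therefore the
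same as star--triangle moves.

Let $W=\mathbb C^2$, with basis $\ket0,\ket1$, and choose $t\in\mathbb C$ with
$t^2+t^{-2}=\delta$. We read diagrams from bottom to top and put
\[
\mathrm{cup}=t\ket{01}+t^{-1}\ket{10},\qquad
\mathrm{cap}=t\bra{01}+t^{-1}\bra{10},\qquad
\TL=\mathrm{cup}\circ\mathrm{cap}.
\]
A closed loop has value $\delta$ and a zigzag is the identity, so the operator
of a crossingless diagram is invariant under isotopy. Now divide the terminals
of a diagram $D$ into two arcs, an input arc $I$ and an output arc $J$. We define
\[
[D]:W^{\ot I}\to W^{\ot J}
\]
by summing over the two smoothings of each crossing. The smoothing that closes
off the two corners labeled $u$ has weight $s(u)$. Changing $I$ and $J$ amounts
to composing with cups and caps, so the operator for one division determines the
operators for all others.

Smoothings of a medial diagram correspond to configurations $\omega$. The open
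arcs of a smoothing form a matching $\mu(\pi)$ that depends only on
$\pi=\pi(\omega)$. By Euler's formula there are $2k(\omega)+|\omega|-|V|-|\pi|$
closed loops, where $|\pi|$ is the number of blocks. Hence
\begin{equation}\label{eq:data}
[D]\ \propto\ \sum_\pi \delta^{-|\pi|}\Lambda(\pi)\,[\mu(\pi)].
\end{equation}
Here and below, $\propto$ means equality up to a nonzero scalar.

A crossing whose bottom and top corners are labeled $u$ gives the operator
\[
R(u)=s(\lambda-u)\,1+s(u)\,\TL
\]
on $W\ot W$. It multiplies $\ket{00}$ and $\ket{11}$ by $s(\lambda-u)$, and
\begin{equation}\label{eq:entries}
R(u)\ket{01}=c_+(u)\ket{01}+s(u)\ket{10},\qquad
R(u)\ket{10}=s(u)\ket{01}+c_-(u)\ket{10},
\end{equation}
where $c_\pm(u)=s(\lambda-u)+t^{\pm2}s(u)$. A subscript $i$ indicates action on
the factors $i$ and $i+1$. From $\TL_i^2=\delta\TL_i$,
$\TL_i\TL_{i\pm1}\TL_i=\TL_i$ and \eqref{eq:trig} we get, for all real $u$ and
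$v$,
\begin{align}
R(u)R(-v)&=s(\lambda-u)s(\lambda+v)\,1+s(\lambda)s(u-v)\,\TL,\label{eq:unit}\\
R_i(u)R_{i+1}(u+v)R_i(v)&=R_{i+1}(v)R_i(u+v)R_{i+1}(u).\label{eq:yb}
\end{align}
In particular $R(u)$ is invertible when $|u|<\lambda$. The Yang--Baxter equation
\eqref{eq:yb} shows that flips preserve $[D]$.

The {\it charge} of a basis vector is its number of ones minus its number of
zeros. All operators $[D]$ preserve charge. We call the ones {\it particles}, so
an operator on $W^{\ot m}$ preserves charge exactly when it preserves the number
of particles.

\begin{proposition}\label{prop:rank}
Let $D$ be reduced, and let $r$ be the number of strands joining $I$ to $J$.
Then $[D]=PQ$, where $Q:W^{\ot I}\to W^{\ot r}$ is surjective,
$P:W^{\ot r}\to W^{\ot J}$ is injective, and both preserve charge.
\end{proposition}

We call a crossing {\it exposed} if it is joined to two consecutive terminals by
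uncrossed segments, which bound a region together with the arc between those
terminals. The proof uses the following familiar fact about reduced diagrams.

\begin{lemma}\label{lem:exposed}
Let $D$ be reduced.
\begin{enumerate}
\item[(i)] If every strand joins $I$ to $J$ and $D$ has a crossing, then some
crossing is exposed at two consecutive terminals of $J$.
\item[(ii)] If some strand has both ends in $J$, then either the same conclusion
holds, or an uncrossed strand joins two consecutive terminals of $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Number the strands by their terminals in $J$. If strand $i$ is crossed, let
$\varphi(i)$ be the first strand it meets on leaving $J$. Choose $i$ minimizing
$|\varphi(i)-i|$, and put $j=\varphi(i)$. The initial segments of $i$ and $j$
cut off a part of the disc, and the segment of $i$ is uncrossed. A strand
crossing the segment of $j$ must therefore end between $i$ and $j$. If there
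were one, then $|\varphi(j)-j|<|j-i|$. So both segments are uncrossed. A strand
starting between $i$ and $j$ could not reach $I$, and hence $|i-j|=1$.

(ii) Take an innermost strand $c$ with both ends in $J$. In the part of the disc
between $c$ and $J$, every strand runs from $J$ to $c$. If two of these cross
there, apply (i) to that part. Otherwise the first of them meets $c$ in an
exposed crossing, or there are none and $c$ is the required uncrossed strand.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rank}]
Cutting off a crossing exposed in $J$ removes an invertible left factor from
$[D]$. Deleting an uncrossed strand between consecutive terminals of $J$ removes
an injective left factor. The same operations in $I$ remove surjective right
factors. All these factors preserve charge, and the new diagram is reduced and
has the same $r$. By Lemma~\ref{lem:exposed}, applied to both arcs, we can
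continue until only $r$ parallel strands remain.
\end{proof}

\begin{corollary}\label{cor:pairing}
If $D$ and $D'$ are reduced and $[D]\propto[D']$, then their strands pair the
terminals in the same way.
\end{corollary}

\begin{proof}
Let $r(i,j)$ count the strands with exactly one end in $\{i,\dots,j\}$. With
this arc as input, $[D]$ has rank $2^{r(i,j)}$, so the two diagrams have the
same function $r$. For $i<j$, the number
$r(i,j-1)+r(i+1,j)-r(i,j)-r(i+1,j-1)$ is $2$ if $i$ and $j$ are paired, and is
$0$ otherwise.
\end{proof}

\subsection{Inverse problem}

Our main result describes all reduced networks with a given boundary law.

\begin{theorem}\label{thm:main}
Let $q>0$. Two reduced circular planar networks with the same boundary vertices
have the same boundary law if and only if they are related by a finite sequence
of star--triangle moves.
\end{theorem}

The proof depends on a rigidity property of a single strand. For
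$u=(u_1,\dots,u_m)$, define
\[
S(u)=R_m(u_m)\cdots R_1(u_1)\quad\text{on } W^{\ot(m+1)}.
\]
This is the operator of a horizontal strand that enters from the left and
crosses $m$ vertical strands, with south-west corners labeled $u_1,\dots,u_m$.
Its four {\it blocks} are the operators on $W^{\ot m}$ given by
\[
S(u)\big(\ket j\ot\xi\big)=\sum_{i=0}^1 S_{ij}(u)\xi\ot\ket i .
\]
By \eqref{eq:entries}, the off-diagonal part of $S_{00}(u)$ moves particles only
to the right. So $S_{00}(u)$ is triangular when the basis is ordered by the sum
of the occupied positions. Its diagonal entries are
\begin{equation}\label{eq:diag}
\prod_{i\ \mathrm{occupied}}s(u_i)\prod_{i\ \mathrm{empty}}s(\lambda-u_i).
\end{equation}

Let $\tau_i$ exchange the entries $i$ and $i+1$ of a tuple. Equation
\eqref{eq:yb} gives
\begin{equation}\label{eq:sort}
\big(R_i(u_{i+1}-u_i)\ot1\big)\,S(u)=S(\tau_iu)\,\big(1\ot R_i(u_{i+1}-u_i)\big).
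\end{equation}
Given a sequence of adjacent transpositions carrying $u\in(0,\lambda)^m$ to
$u'$, compose the corresponding factors $R_i$ from \eqref{eq:sort}, each formed
from the current tuple. We call the result $F$ a {\it sorting operator} from $u$
to $u'$. It is invertible, and $(F\ot1)S(u)=S(u')(1\ot F)$.

\begin{proposition}\label{prop:strand}
Suppose that $0<u_i<\lambda$ and $0<|u_i'|<\lambda$ for $i=1,\dots,m$. Let $g$
and $h$ be invertible charge-preserving operators on $W^{\ot m}$ with
\begin{equation}\label{eq:gh}
(g\ot1)\,S(u)=S(u')\,(1\ot h).
\end{equation}
Then $u'$ is a rearrangement of $u$, and $g=h\propto F$ for every sorting
operator $F$ from $u$ to $u'$.
\end{proposition}

\begin{remark}
If one assumes that $g=h$ and that \eqref{eq:gh} persists when the same
arbitrary number is added to all the $u_i$ and $u_i'$, this is essentially the
classification of tensor products of evaluation modules~\cite{CP}. We have the
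equation at only one value of the spectral parameter, with unrelated operators
on its two sides. The operators $X(z)$ and $K$ below come from the Gauss
decomposition of Ding and Frenkel~\cite{DF}. Step 3 is the standard singular
vector argument, as in~\cite[Section 3.3]{Molev}.
\end{remark}

\begin{proof}[Proof of Proposition \ref{prop:strand}]
Write $u+z$ for $(u_1+z,\dots,u_m+z)$. In terms of blocks, \eqref{eq:gh} reads
\begin{equation}\label{eq:gh0}
g\,S_{ij}(u)=S_{ij}(u')\,h .
\end{equation}

{\it Step 1: $u'$ is a rearrangement of $u$.} By \eqref{eq:unit},
$S(u)^{-1}\propto R_1(-u_1)\cdots R_m(-u_m)$. If we allow real labels, this
product is again a horizontal strand crossing $m$ vertical ones, now entering
from the right. Its south-east corners are labeled $-u_i$, so its south-west
corners are labeled $u_i+\lambda$. Bend the two ends of the horizontal strand
with a cup and a cap. This shows that its blocks are the four operators
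$S_{ij}(u+\lambda)$, in a fixed order and multiplied by fixed powers of $t$. The
same holds for $u'$. Since \eqref{eq:gh} gives
$(1\ot h)S(u)^{-1}=S(u')^{-1}(g\ot1)$, there is a scalar $\gamma\ne0$, equal to
$1$ if $u=u'$, such that
\begin{equation}\label{eq:gh1}
h\,S_{ij}(u+\lambda)=\gamma\,S_{ij}(u'+\lambda)\,g .
\end{equation}

Put $K(u)=S_{00}(u+\lambda)S_{00}(u)$. Then $hK(u)=\gamma K(u')h$. By
\eqref{eq:diag}, $K(u)$ is triangular and invertible. Its eigenvalues on
one-particle vectors, divided by its eigenvalue on $\ket{0\cdots0}$, are
\[
-\frac{s(\lambda+u_i)}{s(\lambda-u_i)}=-1-\delta x(u_i),\qquad i=1,\dots,m.
\]
The same formula holds for $u'$. As $h$ preserves the number of particles, the
two lists agree with multiplicity. The claim follows because $x$ is injective on
$(-\lambda,\lambda)$.

Fix a sorting operator $F$, and replace $g,h$ by $F^{-1}g,F^{-1}h$. We may now
assume that $u'=u$, and must prove that $g=h$ is a scalar.

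{\it Step 2: $h$ commutes with a one-parameter family.} Put
\[
A(z)=S_{00}(u+z),\qquad B(z)=S_{01}(u+z),\qquad X(z)=B(z)A(z)^{-1},
\]
the last wherever it is defined. The operator $A(z)$ preserves the number of
particles, and $B(z)$ raises it by one. Two parallel horizontal strands give the
operator $T(w,z)=(S(u+w)\ot1)(1\ot S(u+z))$. Applying \eqref{eq:yb} at each
vertical strand, we find
\[
T(w,z)\,R_1(z-w)=R_{m+1}(z-w)\,T(z,w).
\]
Take the output $\bra{00}$ on the horizontal strands. The input $\ket{00}$ gives
$A(w)A(z)=A(z)A(w)$, and the input $\ket{10}$ gives
\[
s(z-w)A(w)B(z)+c_-(z-w)B(w)A(z)=s(\lambda-z+w)B(z)A(w).
\]
Multiplication on the right by $A(z)^{-1}A(w)^{-1}$ yields
\begin{equation}\label{eq:exch}
s(z-w)\,A(w)X(z)A(w)^{-1}=s(\lambda-z+w)\,X(z)-c_-(z-w)\,X(w).
\end{equation}
By \eqref{eq:diag}, this applies for $w\in\{0,\lambda\}$ and all $z$ in some
interval $(0,\varepsilon)$.

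By \eqref{eq:gh0}, $g=A(0)hA(0)^{-1}$ and $g$ commutes with $X(0)$. By
\eqref{eq:gh1}, $h=A(\lambda)gA(\lambda)^{-1}$ and $h$ commutes with
$X(\lambda)$. Take the commutator of \eqref{eq:exch} with $g$ at $w=0$, and with
$h$ at $w=\lambda$. The last term drops out each time, leaving
\begin{align*}
s(z)\,A(0)\,[h,X(z)]\,A(0)^{-1}&=s(\lambda-z)\,[g,X(z)],\\
s(z-\lambda)\,A(\lambda)\,[g,X(z)]\,A(\lambda)^{-1}&=s(2\lambda-z)\,[h,X(z)].
\end{align*}
With $K=A(\lambda)A(0)$, these combine to
\begin{equation}\label{eq:eig}
K\,[h,X(z)]\,K^{-1}=-\frac{s(2\lambda-z)}{s(z)}\,[h,X(z)].
\end{equation}
The scalar on the right has derivative $s(2\lambda)/s(z)^2>0$, while conjugation
by $K$ has only finitely many eigenvalues. Hence $[h,X(z)]=0$ for all but
finitely many $z\in(0,\varepsilon)$, and by continuity for all of them.

{\it Step 3: a covector $\eta$ with $\eta B(z)=0$ for all $z$ is a multiple of
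$\bra{0\cdots0}$.} We use induction on $m$, the case $m=0$ being trivial. Let
$\hat A,\hat B$ be the operators for $(u_2,\dots,u_m)$, and write
$\eta=\bra0\ot\eta_0+\bra1\ot\eta_1$. By \eqref{eq:entries}, the equation
$\eta B(z)=0$ splits into
\[
s(\lambda-u_1-z)\,\eta_1\hat B(z)=0,\qquad
c_-(u_1+z)\,\eta_1\hat A(z)+s(u_1+z)\,\eta_0\hat B(z)=0 .
\]
All entries are analytic in $z$. The first equation and the induction hypothesis
give $\eta_1=\kappa\bra{0\cdots0}$. At $z=-u_1$ the second becomes
\[
\kappa\,s(\lambda)\prod_{i=2}^m s(\lambda-u_i+u_1)=0 .
\]
Since $|u_i-u_1|<\lambda$, we get $\kappa=0$. Then $\eta_0\hat B(z)=0$ for all
$z$, and the induction hypothesis applies to $\eta_0$.

{\it Step 4: $h$ is a scalar.} Subtract a scalar from $h$ to obtain an operator
$h_0$ that annihilates $\ket{0\cdots0}$. Suppose that $h_0$ vanishes on vectors
with $k-1$ particles, where $k\ge1$. On those vectors Step 2 gives
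\[
h_0B(z)=X(z)h_0A(z)=0
\]
for $z\in(0,\varepsilon)$, and so $h_0B(z)=0$ there for all $z$. Each row of the
$k$-particle block of $h_0$ thus satisfies the hypothesis of Step 3, and must be
zero. By induction $h_0=0$. Finally $g=A(0)hA(0)^{-1}=h$.
\end{proof}

We also need to identify the individual factors in a product of $R$-matrices.

\begin{lemma}\label{lem:bruhat}
Suppose that
\[
R_{i_L}(\theta_L)\cdots R_{i_1}(\theta_1)\ \propto\
R_{j_M}(\theta'_M)\cdots R_{j_1}(\theta'_1),
\]
where all parameters lie in $(-\lambda,\lambda)\setminus\{0\}$, and where
$\tau_{i_L}\cdots\tau_{i_1}$ and $\tau_{j_M}\cdots\tau_{j_1}$ are reduced words.
Then the two words represent the same permutation. If the words are identical,
then $\theta_k=\theta'_k$ for all $k$.
\end{lemma}

\begin{proof}
Restrict to one-particle vectors, and let $\mathcal B$ be the group of
invertible upper triangular matrices. We use the Bruhat
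decomposition~\cite[Sections 28--29]{Humphreys}: the double cosets
$\mathcal B\sigma\mathcal B$ of distinct permutations are disjoint, and
$\mathcal B\sigma\mathcal B\cdot\mathcal B\tau_i\mathcal B
=\mathcal B\sigma\tau_i\mathcal B$ when $\sigma\tau_i$ is longer than $\sigma$.
An invertible operator $a1+b\TL_i$ with $b\neq0$ has exactly one nonzero entry
below the diagonal, in position $(i+1,i)$, so it lies in
$\mathcal B\tau_i\mathcal B$. Each product therefore lies in the double coset of
its permutation, which proves the first claim.

If the words are identical, write the hypothesis as
$YR_i(\theta_1)\propto Y'R_i(\theta_1')$, and call the common permutation
$\sigma$. Then $Y,Y'\in\mathcal B\sigma\tau_i\mathcal B$ and
$Y'\propto YR_i(\theta_1)R_i(-\theta_1')$. If $\theta_1\ne\theta_1'$, then
\eqref{eq:unit} puts the right side in $\mathcal B\sigma\mathcal B$, a
contradiction. Cancel the common factor and repeat.
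\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Star--triangle moves preserve the boundary law. For the converse, by
\eqref{eq:data}, it suffices to show that any two reduced diagrams with
$[D]\propto[D']$ are related by flips. We argue by induction on the total number
of strands and crossings of $D$, starting from the empty diagram. By
Corollary~\ref{cor:pairing}, $D$ and $D'$ pair the terminals in the same way.

If a strand joins two consecutive terminals, it is uncrossed in both diagrams.
We delete it from both and apply the induction hypothesis. Otherwise,
Lemma~\ref{lem:exposed}(ii) with $I=\emptyset$ gives an exposed crossing of $D$.
Let $\alpha,\beta$ be its terminals, in counterclockwise order. In either
diagram, let $a$ and $b$ be the strands starting at $\alpha$ and $\beta$. They
cross in $D'$ as well. We will expose this crossing of $D'$ by flips, and show
that it has the same labels as in $D$.

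{\it Step 1: cutting along $a$.} Draw both diagrams with $a$ horizontal and
$\alpha$ at its left end. Then $\beta$ is the leftmost terminal below $a$. The
same number $N$ of strands cross $a$ in both diagrams. Taking $\alpha$ and the
terminals below $a$ as inputs, we have
\[
[D]=(P\ot1)\,S(u)\,(1\ot Q),\qquad [D']=(P'\ot1)\,S(u')\,(1\ot Q'),
\]
with $u,u'\in(0,\lambda)^N$. Here $Q,Q'$ are the operators of the parts below
$a$, and $P,P'$ are those of the parts above it. No strand crosses $a$ twice, so
by Proposition~\ref{prop:rank} the maps $Q,Q'$ are surjective and $P,P'$ are
injective. After absorbing a scalar into $P'$, we have
\[
P\,S_{ij}(u)\,Q=P'\,S_{ij}(u')\,Q'\qquad\text{for all } i,j.
\]
The blocks $S_{00}$ are invertible, so $\ker Q=\ker Q'$ and
$\operatorname{im}P=\operatorname{im}P'$. Hence $Q'=hQ$ and $P=P'g$ for unique
invertible operators $g$ and $h$. These preserve charge because $P,P',Q,Q'$ do.
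Canceling $P'$ and $Q$ gives \eqref{eq:gh0}. By Proposition~\ref{prop:strand},
$u'$ is a rearrangement of $u$, and $h$ is proportional to every sorting
operator from $u$ to $u'$.

Let $\ell+1$ be the first index with $u'_{\ell+1}=u_1$. Sort $u$ by first
rearranging its last $N-1$ entries and then moving $u_1$ through $\ell$ places
to the right. This gives
\begin{equation}\label{eq:h1}
h\ \propto\ \big(S(v)\ot1^{\ot(N-\ell-1)}\big)(1\ot F_0),\qquad
v_i=u'_i-u_1\quad(1\le i\le\ell),
\end{equation}
where $F_0$ is a sorting operator. By the choice of $\ell$, we have
$0<|v_i|<\lambda$.

{\it Step 2: a second expression for $h$.} In $D$ the strand $b$ runs directly
from $\beta$ to the first crossing on $a$. So $Q=1\ot Q_0$ with $Q_0$
surjective, and $u_1$ labels the corner of the exposed crossing that faces the
circle.

In $D'$, suppose that $b$ is the $(m+1)$st strand to cross $a$. The initial
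segments of $a$ and $b$ bound a {\it wedge} together with the arc $\alpha\beta$.
This arc contains no other terminal, so each strand that meets the wedge enters
through $b$ and leaves through $a$. There are $m$ such strands. Let $C$ be the
operator of the diagram inside the wedge, read from $b$ to $a$. The initial
segment of $b$ contributes an operator $S(w)$ with $w\in(0,\lambda)^m$. Thus
\[
Q'=\big((C\ot1)S(w)\ot1^{\ot(N-m-1)}\big)(1\ot Q_0'),
\]
where $Q_0'$ is the operator of the rest of the diagram below $a$. By
Proposition~\ref{prop:rank}, $C$ is invertible. Since $Q'$ is surjective, so is
$Q_0'$. From $Q'=hQ$ we get $\ker Q_0'=\ker Q_0$, and hence $Q_0'=h_1Q_0$ with
$h_1$ invertible and charge-preserving. Canceling $1\ot Q_0$ gives
\begin{equation}\label{eq:h2}
h=\big((C\ot1)S(w)\ot1^{\ot(N-m-1)}\big)(1\ot h_1).
\end{equation}

Apply $h$ to $\ket{10\cdots0}$, and consider the rightmost position at which the
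particle appears with nonzero coefficient. By \eqref{eq:h1} it is $\ell+1$,
since $\prod s(v_i)\ne0$. By \eqref{eq:h2} it is $m+1$, since
$\prod s(w_i)\neq0$. Therefore $\ell=m$, and in particular
\begin{equation}\label{eq:label}
u'_{m+1}=u_1 .
\end{equation}

{\it Step 3: identifying the wedge.} Comparing \eqref{eq:h1} and \eqref{eq:h2},
we obtain
\[
\big(S(v)^{-1}(C\ot1)S(w)\big)\ot1^{\ot(N-m-1)}\ \propto\ 1\ot F_0h_1^{-1}.
\]
So $S(v)^{-1}(C\ot1)S(w)=1\ot h_2$ for an invertible charge-preserving operator
$h_2$ on $W^{\ot m}$. Equivalently,
\[
(C\ot1)\,S(w)=S(v)\,(1\ot h_2).
\]
We apply Proposition~\ref{prop:strand} a second time. It shows that $v$ is a
rearrangement of $w$, and that $C$ is proportional to every sorting operator
from $w$ to $v$.

By repeated use of Lemma~\ref{lem:exposed}(i), the crossings in the wedge can be
ordered so that
\[
C=R_{i_L}(\theta_L)\cdots R_{i_1}(\theta_1),\qquad \theta_k\in(0,\lambda).
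\]
The word is reduced because no two strands cross twice. Let $\rho$ be a shortest
permutation carrying $w$ to $v$. A reduced word for $\rho$ never exchanges equal
entries, since that exchange could be omitted. Its sorting operator therefore
has nonzero parameters. By the first part of Lemma~\ref{lem:bruhat}, the word of
$C$ represents $\rho$. We may thus form a sorting operator with this very word,
and by the second part its parameters are $\theta_1,\dots,\theta_L$. In other
words, $C$ is a sorting operator from $w$ to $v$, factor by factor.

{\it Step 4: emptying the wedge.} If $L\ge1$, put $i=i_1$. The first crossing of
$C$ and the $i$th and $(i+1)$st crossings on $b$ bound a triangular region. Its
labels are
\[
\theta_1=w_{i+1}-w_i,\qquad w_i,\qquad \lambda-w_{i+1},
\]
so it is flat. Flipping it moves one crossing out of the wedge and replaces $w$
by $\tau_iw$, as in \eqref{eq:sort}. After $L$ such flips the wedge has no
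interior crossing, and the labels along $b$ are $v_1,\dots,v_m$.

The strands $a$ and $b$ now bound a triangular region with the $m$th strand of
the wedge. By \eqref{eq:h1} and \eqref{eq:label}, its labels are
\[
u_1,\qquad \lambda-u'_m,\qquad v_m=u'_m-u_1 .
\]
It is flat, and flipping it removes that strand from the wedge. The same
computation applies to the strands $m-1,\dots,1$ in turn.

We arrive at a reduced diagram $D''$ with $[D'']=[D']$, in which the crossing of
$a$ and $b$ is exposed at $\alpha,\beta$ with label $u_1$ facing the circle.
Cutting this crossing off $D$ and $D''$ removes the same invertible factor
$R(u_1)$ from both operators. The remaining diagrams are related by flips, by
the induction hypothesis. Hence so are $D$ and $D'$.
\end{proof}

\begin{corollary}\label{cor:unique}
On a given reduced circular planar graph, the boundary law determines all the
weights. If a reduced network admits no star--triangle move, then no other
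reduced network has its boundary law. On each reduced graph, this is the case
for all weights outside finitely many algebraic hypersurfaces.
\end{corollary}

\begin{proof}
Flips preserve the labels at the crossing of each pair of strands, which gives
the first claim. The second is immediate from Theorem~\ref{thm:main}. The
exceptional hypersurfaces come from \eqref{eq:st}, one for each triangular face
and each interior vertex of degree three.
\end{proof}

The theorem also applies when only spins are observed.

\begin{corollary}
Let $q\ge4$ be an integer. Theorem~\ref{thm:main} and
Corollary~\ref{cor:unique} remain true if the boundary law is replaced by the
joint law of the boundary spins in the $q$-state Potts model with couplings
$\log(1+y_e)$.
\end{corollary}

\begin{proof}
The spins are obtained by coloring the clusters independently and
uniformly~\cite[Section 1.4]{Grimmett}. Their boundary distribution is therefore
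$\sum_\pi\Lambda(\pi)q^{-|\pi|}\mathbf 1_\pi$, where $\mathbf 1_\pi$ is the
indicator of the colorings that are constant on each block. Only noncrossing
partitions occur. Their indicators have Gram matrix $(q^{|\pi\vee\pi'|})$, with
the join taken among all partitions, and this matrix is nonsingular for
$q\ge4$~\cite{Tutte,BC}. So the spin law determines $\Lambda$.
\end{proof}

\begin{remark}
Some hypothesis such as reducedness is needed, since two parallel edges cannot
be distinguished from one. The assumption $q>0$ is used in
Proposition~\ref{prop:strand}. At $q=0$ we have $\delta=s(2\lambda)=0$, and
Steps 1 and 2 of its proof give no information. This is consistent with the
unrestricted $Y$--$\Delta$ transformation for resistors.
\end{remark}

\section{Reconstruction}\label{sec:rec}

\subsection{Removing edges at the boundary}

When the graph is known, the weights can be computed one at a time. We give a
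formula for reduced diagrams, and then two formulas valid on any graph.

Let $D$ be reduced, with a crossing exposed at $\alpha,\beta$. Let $\theta$ be
the label facing the circle, and let $D_0$ be the diagram with this crossing cut
off. Taking all terminals as outputs, we have $[D]=R(\theta)[D_0]$, where $R$
acts on the factors $\alpha,\beta$. Consider the arc of terminals that runs from
$\beta$ to the far end of the strand from $\alpha$, includes both, and avoids
$\alpha$. If $r$ strands leave this arc in $D$, then $r-2$ leave it in $D_0$. By
Proposition~\ref{prop:rank}, some coordinate $f$ with charge $\pm r$ on the arc
is nonzero on $[D]$, and every such coordinate vanishes on $[D_0]$. Hence
$f([D])=s(\theta)f(\TL[D_0])$. Since $\TL R(\theta)=s(\lambda+\theta)\TL$, we
conclude that
\begin{equation}\label{eq:peel}
\frac1{x(\theta)}=\frac{f(\TL[D])}{f([D])}-\delta .
\end{equation}
This gives the weight, and then $[D_0]$ up to a scalar. Uncrossed strands
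between consecutive terminals are removed by applying a cap. By
Lemma~\ref{lem:exposed}, the procedure recovers every weight.

For a general network it is convenient to use
\[
Z_G(\pi)=\sum_{\omega:\ \pi(\omega)=\pi}q^{k(\omega)-|\pi|}\prod_{e\in\omega}y_e
\ \propto\ q^{-|\pi|}\Lambda(\pi).
\]
We regard $Z_G$ as a vector in the space with the partitions as basis. It is
known up to a scalar, which will not affect the recovered weights.

\begin{lemma}\label{lem:remove}
Let $e=\{v,w\}$ be an edge with $v\in\partial V$.
\begin{enumerate}
\item[(i)] Suppose that $w\in\partial V$. Let $\mathcal J$ be the linear map that
merges the blocks of $v$ and $w$. Then $Z_{G-e}=(1-p_e\mathcal J)Z_G$. If a
partition $\pi$ can occur in $G$ but not in $G-e$, then
\begin{equation}\label{eq:edge}
p_e=\frac{Z_G(\pi)}{(\mathcal JZ_G)(\pi)} .
\end{equation}
\item[(ii)] Suppose that $v$ has degree one. Then $Z_G$ and $y_e$ determine
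$Z_{G-v}$, where $G-v$ has boundary $(\partial V\setminus\{v\})\cup\{w\}$. Let
$\pi$ be a partition of $\partial V\setminus\{v\}$ that can occur in $G-v$, and
only with $w$ connected to $\partial V\setminus\{v\}$. Then
\begin{equation}\label{eq:spike}
y_e=\frac{\sum_{\pi'}Z_G(\pi')}{Z_G(\pi\cup\{\{v\}\})},
\end{equation}
where $\pi'$ runs over the ways of adding $v$ to a block of $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Summing over the state of $e$ gives $Z_G=(1+y_e\mathcal J)Z_{G-e}$. Since
$\mathcal J^2=\mathcal J$, the inverse of $1+y_e\mathcal J$ is
$1-p_e\mathcal J$. Evaluation at $\pi$ gives \eqref{eq:edge}.

(ii) If $w\in\partial V$, remove $e$ by (i) and discard the isolated vertex $v$.
Otherwise identify the two boundaries by renaming $w$ as $v$. Let $\mathcal H$
be the linear map that makes $v$ a singleton, with a factor $q$ if it was one
already. Then $Z_G=(y_e+\mathcal H)Z_{G-v}$ and $\mathcal H^2=q\mathcal H$, so
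\[
Z_{G-v}=\frac1{y_e}\Big(1-\frac{\mathcal H}{y_e+q}\Big)Z_G .
\]
For \eqref{eq:spike}, fix a configuration of $G-v$ inducing $\pi$. Closing $e$
leaves $v$ a singleton, and opening $e$ adds $v$ to a block of $\pi$. The number
of clusters missing the boundary is the same in both cases. The two
contributions to $Z_G$ therefore have ratio $y_e$.
\end{proof}

\subsection{Examples}

Consider first the rectangular networks of~\cite{CM}, which consist of a square
grid with a pendant boundary vertex at both ends of each row and column. The
strands are straight diagonals, so the network is reduced. Every interior region
of its medial diagram has four corners, and no flip is possible. Hence, for
every choice of weights, the boundary law determines both the graph and the
weights among all reduced networks.

Next let $q=1$. Condition \eqref{eq:st} becomes $p_1+p_2+p_3-p_1p_2p_3=1$, which
for equal probabilities gives the critical value $p=2\sin(\pi/18)$ of the
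triangular lattice. Take a reduced piece of that lattice with at least one
triangular face and no interior vertex of degree three, and give all edges the
same probability $p$. By Theorem~\ref{thm:main}, it shares its boundary law with
another reduced network exactly when $p$ is critical.

\section{Exploiting lattice structure}\label{sec:lattice}

On the cubic lattice, a counting argument supplies the partitions required by
Lemma~\ref{lem:remove}, and planarity is no longer needed. We regard a finite
set $\Omega\subset\mathbb Z^d$ as a graph with nearest-neighbor edges. Its
boundary $\partial\Omega$ consists of the vertices of $\Omega$ that have a
lattice neighbor outside $\Omega$.

\begin{theorem}\label{thm:lattice}
Let $d\ge2$ and $q>0$. For every finite $\Omega\subset\mathbb Z^d$, the boundary
law on $\partial\Omega$ determines all the edge weights.
\end{theorem}

\begin{proof}
A {\it $j$-segment} of $\Omega$ is a maximal run of consecutive vertices in the
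coordinate direction $\mathbf e_j$, possibly a single vertex. Let
$\Sigma\subset\Omega$ contain the endpoints of all $j$-segments, and let $\pi_j$
be the partition of $\Sigma$ by segments. We claim that exactly one
configuration induces $\pi_j$, namely the one whose open edges are those
parallel to $\mathbf e_j$.

Indeed, in such a configuration the endpoints of each segment are joined by an
open path, and the paths for different segments are disjoint. Each path has at
least as many vertices as its segment, with equality only if it is that segment.
The segments already cover $\Omega$, so equality holds for all of them. Any
further open edge would join two different segments. This proves the claim.

We now use induction on $|\Omega|$. Choose $v\in\Omega$ with the largest first
coordinate. Then $v$ lies in $\partial\Omega$, as do those of its neighbors
$v\pm\mathbf e_j$, $j\ge2$, that belong to $\Omega$. By the claim with
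$\Sigma=\partial\Omega$, the partition $\pi_j$ can occur only when the edges
from $v$ in direction $j$ are open. So \eqref{eq:edge} gives the weights of all
edges at $v$ in the directions $j\ge2$. Having found them all, we remove these
edges by Lemma~\ref{lem:remove}(i).

Put $\Omega'=\Omega\setminus\{v\}$ and $w=v-\mathbf e_1$. If $w\notin\Omega$,
then $v$ is now isolated and $\partial\Omega'=\partial\Omega\setminus\{v\}$, so
we know the boundary law of $\Omega'$. If $w\in\Omega$, then $v$ has degree one.
Each endpoint of a $2$-segment of $\Omega'$ is either an endpoint of a
$2$-segment of $\Omega$ or one of $v\pm\mathbf e_2$. The claim therefore applies
to $\Omega'$ with $\Sigma=\partial\Omega\setminus\{v\}$ and $j=2$. It gives a
partition that can occur, and only with every vertex of $\Omega'$ connected to
$\Sigma$. Thus \eqref{eq:spike} gives the weight of $\{v,w\}$.
Lemma~\ref{lem:remove}(ii) then yields the law for $\Omega'$ on
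$(\partial\Omega\setminus\{v\})\cup\{w\}=\partial\Omega'$. In both cases the
induction hypothesis determines the remaining weights.
\end{proof}

The explicit formulas also give stability on a fixed graph.

\begin{corollary}
Let $G$ be a reduced circular planar graph or a finite subset of $\mathbb Z^d$,
$d\ge2$, and let $\mathcal K\subset(0,\infty)^E$ be compact. There is a constant
$M=M(G,q,\mathcal K)$ such that
\[
\|y-y'\|_\infty\le M\,\|\Lambda_y-\Lambda_{y'}\|_1
\qquad\text{for all } y,y'\in\mathcal K .
\]
\end{corollary}

\begin{proof}
Each step of the reconstruction is a rational operation whose denominator is
nonzero at the true data. So $y\mapsto\Lambda_y$ has a smooth left inverse near
each point. If the estimate failed, there would be convergent sequences
$y_k\neq y_k'$ in $\mathcal K$ with
$\|\Lambda_{y_k}-\Lambda_{y_k'}\|_1=o(\|y_k-y_k'\|_\infty)$. Their limits would
coincide by uniqueness, contradicting the existence of the local inverse.
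\end{proof}

We make no claim about the growth of $M$ with the size of the graph. The
partitions used in the reconstruction can be very unlikely, so the formulas need
not give an efficient statistical estimator.

\end{document}
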